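\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\E}{\mathcal E}
\newcommand{\hh}{\mathcal H^{n-1}}
\newcommand{\hc}{\mathcal H^{n-1}_\infty}
\newcommand{\Ln}{\mathcal L^n}
\newcommand{\ep}{\varepsilon}

\title{Endpoint Sobolev inequalities for the symmetric gradient\\ in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An inequality of Cianchi and Maz'ya bounds a vector field on any open subset of $\rn$ by the $L^p$ norm of its symmetric gradient and a norm of its boundary values. It concerns exponents $1<p<n$ and measures with growth exponent $\alpha\in(n-1,n]$. We prove it for $1\le p<n$ and $n-1\le\alpha\le n$, and show that no smaller $\alpha$ is admissible. The case $p=1$, $\alpha=n-1$ contains the Maz'ya--Meyers--Ziemer trace inequality with the gradient replaced by its symmetric part. The proof rests on a pointwise estimate that takes the place of the coarea formula. The same estimate shows that, for a function of bounded deformation, $\hh$-almost every point is either a Lebesgue point or a jump point.
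\end{abstract}

\section{Introduction}

In plasticity, fracture and fluid mechanics, energy bounds for a field $\bu:\Omega\to\rn$ usually control only its symmetric gradient
$$\E\bu=\tfrac12\big(\nabla\bu+(\nabla\bu)^T\big),$$
see e.g.\ \cite{Te}. Here $\Omega$ is an open subset of $\rn$, $n\ge2$. Korn's inequality, which recovers $\nabla\bu$ from $\E\bu$, needs some regularity of $\Omega$, and it is false in $L^1$ on every domain \cite{Or}. Sobolev inequalities for $\E\bu$ in rough domains, or in $L^1$, therefore require proofs of their own.

Let $E^{1,p}(\Omega)$ be the space of fields $\bu\in L^1_{\rm loc}(\Omega)$ with $|\E\bu|\in L^p(\Omega)$, and let $C_b(\overline\Omega)$ be the space of continuous fields on $\overline\Omega$ with bounded support. Let $\mu$ be a Borel measure on $\Omega$ such that
\begin{equation}\label{measure}
\mu(B_r(x)\cap\Omega)\le C_\mu r^\alpha\qquad\text{for $x\in\Omega$ and $r>0$.}
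\end{equation}
Cianchi and Maz'ya \cite[Theorem 4.1]{CM} proved that, if $1<p<n$ and $n-1<\alpha\le n$, then
\begin{equation}\label{basic}
\|\bu\|_{L^{\frac{\alpha p}{n-p}}(\Omega,\mu)}\le C\Big(\|\E\bu\|_{L^p(\Omega)}+\|\bu\|_{L^{\frac{p(n-1)}{n-p}}(\partial\Omega)}\Big)
\end{equation}
for all $\bu\in E^{1,p}(\Omega)\cap C_b(\overline\Omega)$, with $C$ independent of $\Omega$. The boundary carries the Hausdorff measure $\hh$. Their argument, like that of \cite{CM16} for the full gradient, bounds $|\bu|$ by two positive potentials, and both strict lower bounds, $p>1$ and $\alpha>n-1$, enter in the estimates of these potentials. Inequalities of Friedrichs type are treated in \cite{CM20}. For bounded sets of finite perimeter and the Lebesgue measure, a related embedding, which includes $p=1$, is due to Chemetov and Mazzucato \cite{ChMa}.

In this paper we determine the whole range of validity of \eqref{basic}. \emph{If $1\le p<n$ and $0<\alpha\le n$, then \eqref{basic} holds for all $\Omega$ and $\mu$ if and only if $\alpha\ge n-1$.} All admissible cases follow from a single inequality, which involves the Hausdorff content $\hc$ and no measure $\mu$:
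\begin{equation}\label{basiccontent}
\Big(\int_\Omega|\bu|^q\,d\hc\Big)^{\frac1q}\le C(n,p)\big(\|\E\bu\|_{L^p(\Omega)}+\|\bu\|_{L^q(\partial\Omega)}\big),\qquad q=\frac{p(n-1)}{n-p}.
\end{equation}
This is Theorem \ref{main}. We also extend the rearrangement estimate and the reduction principle of \cite{CM} to $\alpha=n-1$.

The main difficulty is already present in $\rn$. For $p=1$ and $\alpha=n-1$, inequality \eqref{basic} gives
\begin{equation}\label{MZ}
\int_\rn|\bu|\,d\mu\le C(n)\,\sup_{x,r}\frac{\mu(B_r(x))}{r^{n-1}}\int_\rn|\E\bu|\,dx\qquad\text{for $\bu\in C^\infty_0(\rn)$.}
\end{equation}
With $\nabla\bu$ in place of $\E\bu$, this is a theorem of Maz'ya and of Meyers and Ziemer \cite{Ma,MZ}, which is proved by the coarea formula. For $\E\bu$ and $p=1$, the case of the Lebesgue measure goes back to Strauss \cite{Str}, with a Lorentz refinement in \cite{SV}. Gmeineder, Rai\c{t}\u{a} and Van Schaftingen \cite{GRV} reached every $\alpha>n-1$ in $\rn$, for all elliptic and cancelling operators. They pointed out that, for general measures, the endpoint $\alpha=n-1$ was known only for full derivatives. Traces on hyperplanes and Lipschitz hypersurfaces are available \cite{Te,BDG,GRV}, and Stolyarov \cite{St25} has established endpoint trace inequalities in a martingale model. To our knowledge, \eqref{MZ} has remained open.

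Our method also yields the Federer--Vol'pert theorem for functions of bounded deformation (Corollary \ref{FV}). This question was left open by Ambrosio, Coscia and Dal Maso \cite{ACD}, and was settled for the subspaces $SBD^p$, $p>1$, by Conti, Focardi and Iurlano \cite{CFI}.

As in \cite{CM}, we start by integrating $\bu\cdot\vartheta$ along rays of direction $\vartheta$. We do not take absolute values, however. If $\E\bu$ points roughly along a fixed matrix, the weights of the rays can be chosen so that the resulting kernel has a favourable sign, and then its contribution can be dropped. A stopping time argument shows that the total cost of changing that matrix, over all places and scales, is bounded by the mass of $\E\bu$. The distinction between cubes where a vector measure has nearly constant direction and cubes where it cancels comes from the flat/convex decomposition of Ayoush, Stolyarov and Wojciechowski \cite{ASW}, developed in $\rn$ in \cite{St22}. To pass to arbitrary domains with $p>1$, we truncate the components $\bu\cdot\vartheta$ along lines, as in Dal Maso's space $GBD$ \cite{DM}, and use a Whitney type regularization.

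We make no claim about operators other than $\E$, and the conditions in our reduction principle are only shown to be sufficient.

\section{A pointwise estimate}\label{sec2}

Unless otherwise stated, $C$ denotes a constant depending only on $n$. Balls are open, and $B_r=B_r(0)$. We write $\mathbb M$ for the space of symmetric $n\times n$ matrices, with scalar product $A:A'$ and the associated norm. A field $\bu\in L^1$ belongs to $BD$ if $\E\bu$ is a finite measure. A rigid motion is an affine field $\pi$ with $\E\pi=0$. For a ball $B$, set
$$\omega(B)=\min_{\pi\ \rm rigid}\fint_B|\bu-\pi|\,dy .$$
The uncentered maximal function of $|\bu|$ is denoted by $M\bu$.

The Hausdorff content and the corresponding Choquet integral are
$$\hc(G)=\inf\Big\{\sum_jr_j^{n-1}:G\subset\bigcup_jB_{r_j}(x_j)\Big\},\qquad\int f\,d\hc=\int_0^\infty\hc(\{f>t\})\,dt .$$
The content is countably subadditive and has the same null sets as $\hh$. We need two classical facts. First, by Frostman's lemma \cite[Theorem 8.8]{Mat},
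\begin{equation}\label{inner}
\hc(U)\le C\sup\{\hc(F):F\subset U\text{ compact}\}\qquad\text{if $U$ is open.}
\end{equation}
Second, the content of an open set of finite measure is at most $C$ times its perimeter, by the boxing inequality \cite{Gu}. Together with the coarea formula for scalar $BV$ functions, this gives
\begin{equation}\label{bumps}
\int\sum_ja_j\chi_{U_j}\,d\hc\le C\sum_ja_j\rho_j^{n-1}
\end{equation}
for numbers $a_j\ge0$ and balls $U_j$ with bounded radii $\rho_j$.

\begin{theorem}\label{point}{\bf [Pointwise estimate]}
Let $\bu\in BD(\rn)$ and $s_0>0$. There exist countably many balls $U_j$, with radii $\rho_j\le Cs_0$, and numbers $a_j\ge0$, such that
\begin{equation}\label{point1}
\sum_ja_j\rho_j^{n-1}\le C|\E\bu|(\rn)
\end{equation}
and
\begin{equation}\label{point2}
\fint_{B_r(x)}|\bu-\pi|\,dy\le C\fint_{B_s(x)}|\bu-\pi|\,dy+\sum_{j:\,\rho_j\le Cs}a_j\chi_{U_j}(x)
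\end{equation}
for every $x\in\rn$, every rigid motion $\pi$, and $0<r\le s\le s_0$.
\end{theorem}

\begin{corollary}\label{cap}{\bf [Capacitary inequality]}
If $\bu\in BD(\rn)$, then
\begin{equation}\label{cap1}
\int_\rn M\bu\,d\hc\le C|\E\bu|(\rn).
\end{equation}
\end{corollary}

Let $S_\bu$ be the set of points that are not Lebesgue points of $\bu$, and let $J_\bu$ be the approximate jump set of $\bu$.

\begin{corollary}\label{FV}{\bf [Lebesgue points]}
If $\Omega$ is open and $\bu\in BD(\Omega)$, then $\hh(S_\bu\setminus J_\bu)=0$.
\end{corollary}

The proof of Theorem \ref{point} requires three lemmas. Fix $\bu\in BD(\rn)$ and put $\lambda=\E\bu$. For a scalar or matrix valued function $\phi$ on $\rn$ and $r>0$, define
$$\|\phi\|_{(r)}=\sup|\phi|+r^{\frac12}\sup_{y\ne z}\frac{|\phi(y)-\phi(z)|}{|y-z|^{1/2}} .$$
If $B$ is a ball of radius $r$, let $\mathcal T(B)$ be the class of those $\phi$ that vanish outside $B$ and satisfy $\|\phi\|_{(r)}\le1$. For a measurable kernel $H$, of class $C^1$ in $w\neq y$, we shall use the implication
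\begin{equation}\label{kernel}
|H(y,w)|+|w-y|\,|\nabla_wH(y,w)|\le C|w-y|^{1-n}\quad\Longrightarrow\quad\Big\|\int_{B_1}H(y,\cdot)\,dy\Big\|_{(1)}\le C .
\end{equation}
Indeed, splitting the integral at $|w-y|=2|w-w'|$ bounds its increment between $w$ and $w'$ by $C|w-w'|\log(2+|w-w'|^{-1})$.

The first lemma is a form of the Korn--Poincar\'e inequality.

\begin{lemma}\label{poinc}
If $B$ is a ball of radius $r$, then
$$\omega(B)\le Cr^{1-n}\sup\Big\{\Big|\int\phi\,d\lambda\Big|:\ \phi\in\mathcal T(B)\text{ scalar},\ \phi\ge0\Big\}.$$
\end{lemma}

\begin{proof}
We may assume that $B=B_1$. Fix $\varrho\in C_0^\infty(B)$ with integral $1$. If $\bu$ is smooth, then
$$(\bu(y)-\bu(z))\cdot(y-z)=\int_0^1\E\bu(z+s(y-z)):(y-z)\otimes(y-z)\,ds .$$
Multiply by $\partial_i\varrho(z)$ and integrate in $z$. For $y\in B$ we obtain
$$u^i(y)-a^i(y)=\int H_i(y,w):\E\bu(w)\,dw,$$
where
$$a^i(y)=\int\partial_i\varrho(z)\,\bu(z)\cdot(y-z)\,dz,\qquad H_i(y,w)=(w-y)\otimes(w-y)\int_1^\infty\partial_i\varrho(y+\tau(w-y))\tau^n\,d\tau .$$
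The field ${\bf a}=(a^i)$ is affine, and $\E{\bf a}=-\int\varrho\,d\lambda$. The kernels $H_i$ vanish for $w\notin B$ and fulfil the hypothesis of \eqref{kernel}. Hence, if $\psi:B\to\rn$ is measurable and $|\psi|\le1$,
$$\int_B(\bu-{\bf a})\cdot\psi\,dy=\int\sigma:d\lambda,\qquad\text{where}\quad\sigma=\sum_i\int_B\psi^i(y)H_i(y,\cdot)\,dy\in C\,\mathcal T(B).$$
These identities extend to $BD$ by mollification. Since ${\bf a}(y)-(\E{\bf a})y$ is rigid, the conclusion follows on splitting $\varrho$ and the entries of $\sigma$ into their positive and negative parts.
\end{proof}

Set $b=4^{n+1}$, $r_k=b^{-k}$ and $\kappa=1/(2\sqrt n)$. For a unit matrix $e\in\mathbb M$, consider the closed convex cone
$$\Lambda(e)=\{A\in\mathbb M:A:e\ge\kappa|A|\},$$
and, for a ball $B$ of radius $r$, the nonnegative quantity
$$D(e,B)=r^{1-n}\sup\Big\{-\int\sigma:d\lambda\ :\ \sigma\in\mathcal T(B)\text{ with values in }\Lambda(e)\Big\}.$$
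Note that $D(e,B)=0$ if $\lambda$ is the product of $e$ and a positive measure, however large.

\begin{lemma}\label{oneside}
Let $x\in\rn$ and $B^k=B_{r_k}(x)$. If $h<k$, $|e|=1$ and $\pi$ is rigid, then
$$\fint_{B^k}|\bu-\pi|\,dy\le C\fint_{B^h}|\bu-\pi|\,dy+C\sum_{i=h}^{k-1}D(e,B^i).$$
\end{lemma}

\begin{proof}
Replacing $\bu$ by $\bu-\pi$ does not alter $\lambda$, and the argument is local, so we take $\pi=0$. There are a unit eigenvector $\vartheta_0$ of $e$ and a sign $\varsigma=\pm1$ such that $\varsigma\,e\vartheta_0\cdot\vartheta_0\ge2\kappa$. Thus $\varsigma\,e\vartheta\cdot\vartheta\ge\kappa$ on the two caps $\{\vartheta\in\mathbb S^{n-1}:|\vartheta\pm\vartheta_0|\le\kappa/2\}$. Let $g\ge0$ be a nonzero, smooth, even function on $\mathbb S^{n-1}$ supported in these caps, obtained by rotating a function that depends only on $n$. The matrix $G=\int_{\mathbb S^{n-1}}g\,\vartheta\otimes\vartheta\,d\hh$ is positive definite. For $|\xi|\le1$, put
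$$a_\xi(\vartheta)=g(\vartheta)\big(G^{-1}\xi\cdot\vartheta+\varsigma|G^{-1}\xi|\big),\qquad K_\xi(z)=a_\xi\Big(\frac z{|z|}\Big)\frac{z\otimes z}{|z|^{n+1}} .$$
Then $\|a_\xi\|_{C^1}\le C$. Since $g$ is even, $\int_{\mathbb S^{n-1}}a_\xi(\vartheta)\vartheta\,d\hh=\xi$. Since $\varsigma a_\xi\ge0$, the kernel $K_\xi$ takes its values in $\Lambda(e)$.

Fix a smooth non-increasing function $\zeta$ on $[0,\infty)$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. If $\bu$ is smooth, then
$$\bu(y)\cdot\vartheta=-\int_0^\infty\Big[\zeta(t/r_h)\,\E\bu(y+t\vartheta):\vartheta\otimes\vartheta+r_h^{-1}\zeta'(t/r_h)\,\bu(y+t\vartheta)\cdot\vartheta\Big]dt .$$
Multiplying by $a_\xi(\vartheta)$ and integrating over the sphere, we find that, for $y\in B^k$,
\begin{equation}\label{ray}
\bu(y)\cdot\xi\le-\int\zeta(|w-y|/r_h)\,K_\xi(w-y):\E\bu(w)\,dw+C\fint_{B^h}|\bu|\,dw .
\end{equation}
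Write $\zeta(t/r_h)=\sum_{i=h}^{k-1}\zeta_i(t)$, where $\zeta_i(t)=\zeta(t/r_i)-\zeta(t/r_{i+1})\ge0$ for $i<k-1$, and $\zeta_{k-1}(t)=\zeta(t/r_{k-1})$. Let $\xi(\cdot)$ be a measurable field with $|\xi|\le1$. Averaging \eqref{ray} over $B^k$ gives
\begin{equation}\label{ray2}
\fint_{B^k}\bu\cdot\xi\,dy\le-\sum_{i=h}^{k-1}\int\sigma_i:d\lambda+C\fint_{B^h}|\bu|\,dw,
\end{equation}
where
$$\sigma_i(w)=\fint_{B^k}\zeta_i(|w-y|)K_{\xi(y)}(w-y)\,dy .$$
Each $\sigma_i$ takes values in $\Lambda(e)$, and $r_i^{n-1}\sigma_i\in C\,\mathcal T(B^i)$. For $i<k-1$ this holds because the integrand is bounded by $Cr_i^{1-n}$ and its gradient by $Cr_i^{-n}$. For $i=k-1$ it follows from \eqref{kernel} by scaling. By mollification, with $\xi(\cdot)$ kept fixed, \eqref{ray2} holds for $\bu\in BD$. It remains to choose $\xi=\bu/|\bu|$ where $\bu\ne0$.
\end{proof}

We next organize $\lambda$ according to its direction, by means of the well-known shifted grids. For $k\ge0$ and $\tau\in\{0,\frac13\}^n$, the cubes
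$$6r_k\big(j+\tau+[0,1)^n\big),\qquad j\in\mathbb Z^n,$$
form generation $k$ of the grid $\tau$. Each grid is nested, since $b\equiv1\pmod3$. Every ball of radius $r_k$ lies in a cube of generation $k$ of one of the $2^n$ grids, because an open interval of length $2r_k$ cannot meet both $6r_k\mathbb Z$ and $6r_k(\mathbb Z+\frac13)$. An inclusion between two cubes will always refer to cubes of the same grid. The side of a cube $Q$ is $\ell(Q)$, and
$$m(Q)=|\lambda(Q)|$$
is the norm of the matrix $\lambda(Q)$.

Set $N=\dim\mathbb M-1\ge2$ and $\eta=\kappa/(4N)$. For $|e|=1$, define the closed convex cone
$$\Gamma(e)=\{A\in\mathbb M:|A-(A:e)e|\le\eta\,A:e\}=\{A\in\mathbb M:A:e\ge(1-\gamma)|A|\},$$
where $1-\gamma=(1+\eta^2)^{-1/2}$. If $A\in\Gamma(e)$, then $|A|\le2A:e$ and $\big|A-|A|e\big|\le\eta|A|$.

Certain cubes will be called \emph{tops}. All cubes of generation $0$ are tops. Given a top $T$, choose a unit matrix $e_T$ with $\lambda(T)=m(T)e_T$. The maximal cubes $T'\subset T$ with $\lambda(T')\notin\Gamma(e_T)$ are also tops, and are called the \emph{successors} of $T$. The \emph{tree} of $T$ consists of the subcubes of $T$ that lie in no successor of $T$. Every cube $Q$ belongs to the tree of exactly one top $T$, the smallest one containing it. We put $e(Q)=e_T$, so that $\lambda(Q)\in\Gamma(e(Q))$. Finally, let
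$$\Delta(Q)=\sum_{T\subsetneq Q,\ T\ \rm top}\Big(\frac{\ell(T)}{\ell(Q)}\Big)^{\frac12}m(T).$$

\begin{lemma}\label{trees}
{\rm (i)} $\sum_{T\ \rm top}m(T)+\sum_Q\Delta(Q)\le C|\lambda|(\rn)$.

{\rm (ii)} Let $Q$ belong to the tree of $T$. Let $\mathcal A$ be a family of pairwise disjoint subcubes of $Q$ that belong to the same tree and have generation at most $k$. Then
$$\sum_{P\in\mathcal A}m(P)\le2m(Q)+2\sum m(T'),$$
where $T'$ ranges over the successors of $T$ that lie in $Q$ and have generation at most $k$.

{\rm (iii)} If $\phi\ge0$ and $\|\phi\|_{(\ell(Q))}\le1$, then
$${\rm dist}\Big(\int_Q\phi\,d\lambda,\ \Gamma(e(Q))\Big)\le C\Delta(Q),\qquad\Big|\int_Q\phi\,d\lambda\Big|\le C\big(m(Q)+\Delta(Q)\big).$$
\end{lemma}

\begin{proof}
(i) A top $T$ of generation at most $k$ is the disjoint union of the cubes $P$ of generation $k$ in its tree and of its successors $T'$ of generation at most $k$. Therefore
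$$m(T)=\lambda(T):e_T\le\sum m(P)+(1-\gamma)\sum m(T').$$
Sum over all such $T$. All sums are finite, and we obtain $\gamma\sum m(T)\le2^n|\lambda|(\rn)$. Let $k\to\infty$. The bound for $\sum\Delta(Q)$ follows by summing a geometric series over the cubes that contain a given top.

(ii) Complete $\mathcal A$ to a partition of $Q$ by adding the cubes $T'$ that lie in no member of $\mathcal A$, and the remaining cubes of generation $k$. The latter belong to the tree of $T$. Now take the scalar product of $\lambda(Q)$ with $e_T$, and recall that $\lambda(P):e_T\ge m(P)/2$ for all $P$ in this tree.

(iii) Let $t_Q=\inf_Q\phi$. For $P\subsetneq Q$ with parent $\widehat P$, let $t_P=\inf_P\phi-\inf_{\widehat P}\phi$. Then $0\le t_P\le C(\ell(P)/\ell(Q))^{1/2}$, and $\phi=\sum_{P\subset Q}t_P\chi_P$ uniformly on $Q$. Hence
\begin{equation}\label{expand}
\int_Q\phi\,d\lambda=\sum_{P\subset Q}t_P\lambda(P).
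\end{equation}
Let $m_k$ be the sum of $m(T)$ over the tops $T\subsetneq Q$ of generation at most $k$. Consider the cubes $P\subset Q$ of generation $k$. By (ii), the sum of $m(P)$ over those in the same tree as $Q$ is at most $2m(Q)+2m_k$. By (ii) applied to each top $T\subsetneq Q$, the sum over the other ones is at most $4m_k$. Moreover, $\sum_k(6r_k/\ell(Q))^{1/2}m_k\le2\Delta(Q)$. Thus the cubes of the first kind contribute to \eqref{expand} an element of $\Gamma(e(Q))$ of norm at most $C(m(Q)+\Delta(Q))$, and those of the second kind contribute a matrix of norm at most $C\Delta(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
By scaling, we may assume that $s_0=1$. Let $Q^\sharp$ be the ball concentric with $Q$ of radius $\sqrt n\,\ell(Q)$. Let $\ep\in(0,1)$ be a number to be fixed in Step 2. Until then, all constants are independent of $\ep$. Call a cube $Q$ \emph{dominant} if
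$$m(Q)\ge\ep\,\ell(Q)^{n-1}\omega(Q^\sharp),$$
and \emph{leading} if it is maximal among the dominant cubes of its tree. Set
$$c_Q=\begin{cases}\Delta(Q)+m(Q)&\text{if $Q$ is leading,}\\ \Delta(Q)&\text{otherwise.}\end{cases}$$
The leading cubes of one tree are pairwise disjoint. Hence, by Lemma \ref{trees} (i) and (ii),
\begin{equation}\label{sumc}
\sum_Qc_Q\le C|\lambda|(\rn).
\end{equation}

Fix $x\in\rn$ and write $B^k=B_{r_k}(x)$. For every $k\geq 0$ choose a cube $Q_k\supset B^k$ of generation $k$, in any of the grids, and put $e_k=e(Q_k)$. Define
$$d_k=r_k^{1-n}\sum\{c_Q:\ Q\text{ has generation $k$ and meets }B^k\}.$$
Every cube in this sum satisfies $B^k\subset Q^\sharp\subset B^{k-1}$, whence
\begin{equation}\label{compare}
\omega(B^k)\le C\omega(Q^\sharp),\qquad\omega(Q^\sharp)\le C\omega(B^{k-1}).
\end{equation}

\emph{Step 1. If $|e|=1$ and $|e_i-e|\le\kappa/2$, then $D(e,B^i)\le Cd_i$.}

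Let $\sigma\in\mathcal T(B^i)$ take values in $\Lambda(e)$. Then $\sigma:e_i\ge\frac\kappa2|\sigma|$. Complete $e_i$ to an orthonormal basis $e_i,F_1,\dots,F_N$ of $\mathbb M$. We have
$$\sigma=\sum_{j=1}^N\sum_\pm\phi_j^\pm\Big(\frac\kappa{2N}e_i\pm F_j\Big),\qquad\text{where}\quad\phi_j^\pm=\frac1\kappa\,\sigma:e_i\pm\frac12\,\sigma:F_j\ge0 .$$
Since $\eta\le\kappa/(2N)$, the matrices $\frac\kappa{2N}e_i\pm F_j$ have nonnegative scalar product with every element of $\Gamma(e_i)$. Lemma \ref{trees} (iii), applied to $Q_i$ and to fixed multiples of the functions $\phi_j^\pm$, gives
$$-\int\sigma:d\lambda\le C\Delta(Q_i)\le Cr_i^{n-1}d_i .$$

\emph{Step 2. One block of scales.} Given $h\ge0$, let $k$ be the least integer larger than $h$ for which at least one of the following holds:
\begin{itemize}
\item[(A)] a leading cube of generation $k$ meets $B^k$;
\item[(B)] $|e_k-e_h|>\kappa/2$.
\end{itemize}
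Set $k=\infty$ if there is no such integer. By Step 1 and Lemma \ref{oneside} with $e=e_h$,
\begin{equation}\label{block}
\fint_{B^i}|\bu-\pi|\,dy\le C\fint_{B^h}|\bu-\pi|\,dy+C\sum_{j=h}^{i-1}d_j
\end{equation}
for every rigid $\pi$ and every integer $i$ with $h\le i\le k$. We claim that, if $k<\infty$, then
\begin{equation}\label{switch}
\omega(B^k)\le C\ep\,\omega(B^{k-1})+C\ep^{-1}d_k .
\end{equation}
If (A) holds, this follows from \eqref{compare} and the definition of a dominant cube.

Assume that (A) fails, so that (B) holds. Let $\mathcal F$ be the family of the cubes of generation $k$, in the grid of $Q_h$, that meet $B^k$. There are at most $2^n$ of them. They cover $B^k$ and lie in $Q_h$. Suppose that $P\in\mathcal F$ is not in the same tree as $Q_h$. Then the top of its tree is strictly contained in $Q_h$. If $P$ were dominant, it would lie in a leading cube of some generation $j$ with $h<j\le k$. That cube would meet $B^j$, which contradicts either the minimality of $k$ or the failure of (A). So $P$ is not dominant, and by \eqref{compare}
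\begin{equation}\label{nondom}
m(P)\le C\ep\,r_k^{n-1}\omega(B^{k-1}).
\end{equation}
Let $\phi\in\mathcal T(B^k)$, $\phi\ge0$, and put $A=\int\phi\,d\lambda$. Lemma \ref{trees} (iii), applied to $Q_k$, shows that ${\rm dist}(A,\Gamma(e_k))\le Cr_k^{n-1}d_k$. Apply it also to each $P\in\mathcal F$. If $P$ is in the same tree as $Q_h$, use its first inequality. Otherwise, use the second one and \eqref{nondom}. It follows that $A$ has distance at most
$$\beta=Cr_k^{n-1}\big(d_k+\ep\,\omega(B^{k-1})\big)$$
from both $\Gamma(e_k)$ and $\Gamma(e_h)$. Consequently $\big|A-|A|e\big|\le\eta|A|+3\beta$ for $e=e_k$ and for $e=e_h$. By (B),
$$\tfrac\kappa2|A|\le2\eta|A|+6\beta\le\tfrac\kappa4|A|+6\beta .$$
Thus $|A|\le C\beta$, and \eqref{switch} follows from Lemma \ref{poinc}.

We now bound $\omega(B^{k-1})$ in \eqref{switch} by means of \eqref{block}, and fix $\ep=\ep(n)$ so small that
\begin{equation}\label{contract}
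\omega(B^k)\le\tfrac12\,\omega(B^h)+C\sum_{j=h}^kd_j .
\end{equation}

\emph{Step 3. Summation over the blocks.} Let $0\le h\le i$, and let $\pi$ be rigid. Starting from $k_0=h$, repeat Step 2 to obtain $k_0<k_1<\cdots$. Let $J$ be such that $k_J\le i<k_{J+1}$. Summation of \eqref{contract} yields
\begin{equation}\label{sumomega}
\sum_{l=0}^J\omega(B^{k_l})\le2\,\omega(B^h)+C\sum_{j=h}^id_j .
\end{equation}
Let $\pi_0=\pi$, and for $1\le l\le J$ let $\pi_l$ attain $\omega(B^{k_l})$. Put $\omega_l=\fint_{B^{k_l}}|\bu-\pi_l|\,dy$. For $l<J$, inequality \eqref{block} and the equivalence of norms on affine fields give
$$\sup_{B^i}|\pi_{l+1}-\pi_l|\le C\fint_{B^{k_{l+1}}}|\pi_{l+1}-\pi_l|\,dy\le C\Big(\omega_{l+1}+\omega_l+\sum_{k_l\le j<k_{l+1}}d_j\Big).$$
Add these inequalities, use \eqref{block} once more for $\fint_{B^i}|\bu-\pi_J|\,dy$, and apply \eqref{sumomega}. The result is
\begin{equation}\label{discrete}
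\fint_{B^i}|\bu-\pi|\,dy\le C\fint_{B^h}|\bu-\pi|\,dy+C\sum_{j=h}^id_j .
\end{equation}

Take as balls $U_j$ the balls $Q^\sharp$, with coefficients $Cc_Q\ell(Q)^{1-n}$. They do not depend on $x$, and \eqref{point1} follows from \eqref{sumc}. Given $0<r\le s\le1$, let $h\geq 0$ be the least integer with $r_h\le s$. If $r>r_h$, then \eqref{point2} is trivial. Otherwise it follows from \eqref{discrete}, with $i$ the largest integer such that $r_i\ge r$, since $x\in Q^\sharp$ for every cube $Q$ that occurs in some $d_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cap}]
Inequality \eqref{point2}, with $\pi=0$ and $s=s_0$, implies that
$$M\bu\le t_0+C\sum_ja_j\chi_{U_j},\qquad\text{where}\quad t_0=Cs_0^{-n}\|\bu\|_{L^1(\rn)}.$$
By \eqref{bumps} and \eqref{point1}, $\int_{t_0}^\infty\hc(\{M\bu>t\})\,dt\le C|\E\bu|(\rn)$. Let $s_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FV}]
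After multiplication by a cut-off function, we may assume that $\bu\in BD(\rn)$. The set
$$\Theta_\bu=\Big\{x:\limsup_{s\to0}s^{1-n}|\E\bu|(B_s(x))>0\Big\}$$
satisfies $\hh(\Theta_\bu\setminus J_\bu)=0$ by \cite[Proposition 3.5]{ACD}. Apply Theorem \ref{point} with $s_0=1$. By \eqref{bumps}, $\sum_ja_j\chi_{U_j}(x)<\infty$ for $\hh$-a.e.\ $x$. It suffices to show that every such $x\notin\Theta_\bu$ is a Lebesgue point.

By Lemma \ref{poinc}, $\omega(B_s(x))\to0$ as $s\to0$. Let $\pi_s$ attain $\omega(B_s(x))$. Since $\pi_s$ is continuous, \eqref{point2} gives
$$\limsup_{r\to0}\fint_{B_r(x)}|\bu(y)-\pi_s(x)|\,dy\le C\omega(B_s(x))+\sum_{j:\,\rho_j\le Cs}a_j\chi_{U_j}(x).$$
The right-hand side tends to $0$ with $s$. Hence $\pi_s(x)$ satisfies the Cauchy criterion as $s\to0$, and its limit is the Lebesgue value of $\bu$ at $x$.
\end{proof}

\section{Level set inequalities and a reduction principle}\label{sec3}

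We turn to an arbitrary open set $\Omega$. Given $\bu\in C_b(\overline\Omega)$, let $\bar\bu$ be the field that equals $\bu$ in $\Omega$ and vanishes elsewhere.

\begin{theorem}\label{level}{\bf [Level set estimates]}
Let $\Omega$ be an open subset of $\rn$, $n\ge2$, and let $\bu\in E^{1,1}(\Omega)\cap C_b(\overline\Omega)$. Then
\begin{equation}\label{level1}
\int_\Omega|\bu|\,d\hc\le C\Big(\int_\Omega|\E\bu|\,dx+\int_{\partial\Omega}|\bu|\,d\hh\Big).
\end{equation}
Moreover, for every $t>0$,
\begin{equation}\label{level2}
\hc(\{x\in\Omega:|\bu(x)|>Ct\})\le\frac Ct\Big(\int_{\Omega\cap\{M\bar\bu>t\}}|\E\bu|\,dx+\int_{\partial\Omega}(|\bu|-t)_+\,d\hh\Big).
\end{equation}
\end{theorem}

Inequality \eqref{level2} ignores the part of $\partial\Omega$ where $|\bu|\le t$, however large that part may be. For the full gradient one would obtain this by truncating $|\bu|$, but no chain rule of that kind holds for $\E\bu$. We truncate along lines instead. For $t\ge0$, set
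$$\psi_t(s)={\rm sign}(s)\,(|s|-t)_+,\qquad\nu_t=|\E\bu|\,\Ln|_\Omega+(|\bu|-t)_+\,\hh|_{\partial\Omega}.$$

\begin{lemma}\label{slice}
Let $\bu$ be as in Theorem \ref{level}, and assume that $\nu_t$ is finite. For every $\vartheta\in\mathbb S^{n-1}$, the distribution $\partial_\vartheta\psi_t(\bar\bu\cdot\vartheta)$ is a measure on $\rn$, and $|\partial_\vartheta\psi_t(\bar\bu\cdot\vartheta)|\le C\nu_t$.
\end{lemma}

\begin{proof}
In $\Omega$ one has $\partial_\vartheta(\bu\cdot\vartheta)=\E\bu\,\vartheta\cdot\vartheta\in L^1(\Omega)$. Hence, on almost every line $\mathfrak l$ parallel to $\vartheta$, the function $f=\psi_t(\bu\cdot\vartheta)$ is absolutely continuous on each component $I$ of $\mathfrak l\cap\Omega$, with $|f'|\le|\E\bu|$. It has bounded support. It is continuous up to the finite endpoints of $I$, where $|f|\le(|\bu|-t)_+$. A point of $\partial\Omega$ is an endpoint of at most two components. Therefore, for the restriction $\sum_If\chi_I$ of $\psi_t(\bar\bu\cdot\vartheta)$ to $\mathfrak l$, the variation measure is at most
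$$|\E\bu|\,\mathcal H^1|_{\mathfrak l\cap\Omega}+2(|\bu|-t)_+\,\mathcal H^0|_{\mathfrak l\cap\partial\Omega},$$
whenever the latter is finite. Integrate over the lines, and use Eilenberg's inequality \cite[2.10.25]{Fe} in the form
$$\int^*_{\vartheta^\perp}\ \sum_{z\in\partial\Omega\cap(y+\R\vartheta)}g(z)\,dy\le C\int_{\partial\Omega}g\,d\hh\qquad\text{for Borel functions $g\ge0$.}\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
We may assume that the right-hand sides are finite. By Lemma \ref{slice} with $t=0$ and polarization, $\bar\bu\in BD(\rn)$ and $|\E\bar\bu|\le C\nu_0$. Since $|\bu|\le M\bar\bu$ in $\Omega$, Corollary \ref{cap} gives \eqref{level1}.

By homogeneity, it suffices to prove \eqref{level2} for $t=1$. From now on we write $\bu$ for $\bar\bu$. Let $\nu$ be the restriction of $\nu_1$ to the open set $\{M\bu>1\}$, and set
$$\delta(x,r)=r^{1-n}\nu(B_r(x)).$$
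We shall find $L=L(n)$ such that the set $\{x\in\Omega:|\bu(x)|>3L\}$ has content at most $C\nu(\rn)$.

\emph{Step 1. Two Poincar\'e inequalities.} Let $\ep_0=10^{-n}/8$. We claim that, for all $x$ and $r$,
\begin{equation}\label{Pa}
\omega(B_r(x))\le C(1+\delta(x,r)),
\end{equation}
and that
\begin{equation}\label{Pb}
\omega(B_r(x))\le C\delta(x,10r)\qquad\text{if }\fint_{B_{10r}(x)}|\bu-\xi|\,dy\le\ep_0|\xi|\text{ for some $\xi\in\rn$ with $|\xi|\ge10$.}
\end{equation}
By scaling, let $x=0$ and $r=1$. For $y\ne z$ put $\vartheta=(y-z)/|y-z|$ and
$$G(y,z)=(\bu(y)-\bu(z))\cdot\vartheta,\qquad G_1(y,z)=\psi_1(\bu(y)\cdot\vartheta)-\psi_1(\bu(z)\cdot\vartheta).$$
Lemma \ref{slice} and polar coordinates in $y-z$ give
\begin{equation}\label{double}
\int_{B_s}\int_{B_s}|G_1|\,dy\,dz\le C\nu_1(B_s)\qquad\text{for $s=1$ and $s=10$.}
\end{equation}
Next, if $Z\subset B_{10}$ is measurable and $\Ln(Z)\ge\frac12\Ln(B_1)$, then
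\begin{equation}\label{pairs}
\omega(B_1)\le CI,\qquad\text{where}\quad I=\int_{B_1}\int_Z|G|\,dz\,dy .
\end{equation}
Indeed, the Gram matrix of $1,z_1,\dots,z_n$ in $L^2(Z)$ is uniformly positive definite, since thin slabs meet $B_{10}$ in sets of small measure. So there are functions $\varrho_i$ on $Z$ with $|\varrho_i|\le C$, $\int_Z\varrho_i\,dz=0$ and $\int_Z\varrho_iz_j\,dz=-\delta_{ij}$. Integrating $\varrho_i(z)(\bu(y)-\bu(z))\cdot(y-z)$ over $Z$ produces an affine field ${\bf a}$ with $\|\bu-{\bf a}\|_{L^1(B_1)}\le CI$. Hence, for some $z\in Z$, the polynomial $y\mapsto({\bf a}(y)-\bu(z))\cdot(y-z)$ has norm at most $CI$ in $L^1(B_1)$. Its quadratic part is $(\E{\bf a})y\cdot y$. Thus $|\E{\bf a}|\le CI$, and \eqref{pairs} follows.

If $B_1\not\subset\{M\bu>1\}$, then $\omega(B_1)\le\fint_{B_1}|\bu|\,dy\le1$. Otherwise $\nu=\nu_1$ on $B_1$, and we use \eqref{double} and \eqref{pairs}, with $Z=B_1$ and $|G|\le|G_1|+2$. This proves \eqref{Pa}.

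Under the hypothesis of \eqref{Pb}, one has $B_{10}\subset\{M\bu>1\}$. By Chebyshev's inequality, the set
$$Z=\{z\in B_1(8\xi/|\xi|):|\bu(z)-\xi|\le|\xi|/4\}$$
is admissible in \eqref{pairs}. If $y\in B_1$ and $z\in Z$, then $|\xi\cdot\vartheta|\ge\frac35|\xi|$, and so $|\bu(z)\cdot\vartheta|\ge3$. But $|s-s'|\le2|\psi_1(s)-\psi_1(s')|$ whenever $|s'|\ge3$. Hence $|G|\le2|G_1|$ on $B_1\times Z$, and \eqref{Pb} follows from \eqref{double} and \eqref{pairs}.

\emph{Step 2. Mollification.} Let $\bu_r$ be the mollification of $\bu$ at scale $r$, by a fixed radial mollifier supported in $B_1$. Rigid motions are unchanged by this operation, so
\begin{equation}\label{moll}
|\E\bu_r(x)|+|\partial_r\bu_r(x)|\le Cr^{-1}\omega(B_r(x)).
\end{equation}
Set $K=32^{n-1}$. There exists $C_0=C_0(n)$ such that, if $\delta(x,s)\le K$ for all $s\ge r$, then
\begin{equation}\label{osc}
\fint_{B_{10r}(x)}|\bu-\bu_r(x)|\,dy\le C_0,\qquad|\bu_s(y)-\bu_r(x)|\le C_0\quad\text{for $|y-x|\le30r$, $\tfrac r2\le s\le2r$.}
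\end{equation}
To see this, let $\pi_s$ attain $\omega(B_s(x))$. By \eqref{Pa}, $s|\nabla\pi_s-\nabla\pi_{2s}|\le C$ for $s\ge r$. Also, $\nabla\pi_s\to0$ as $s\to\infty$, because $\bu\in L^1(\rn)$. Thus $s|\nabla\pi_s|\le C$ for $s\ge r$. It follows that $\fint_{B_{50r}(x)}|\bu(y)-\pi_{50r}(x)|\,dy\le C$, which implies \eqref{osc}.

Call $x$ \emph{regular} if $\delta(x,r)\le1$ for all $r>0$. By the Vitali covering lemma, the set of the other points has content at most $C\nu(\rn)$. Let
$$L\ge(4C_0+2)/\ep_0$$
be a large constant, to be fixed in Step 3. Let $F$ be a compact subset of $\{x\in\Omega:|\bu(x)|>3L\}$, and let $F_0$ be the set of its regular points. By \eqref{inner}, we only have to show that
\begin{equation}\label{goal}
\hc(F_0)\le C\nu(\rn).
\end{equation}
Since $\bu$ is continuous in $\Omega$, there is $\rho_0>0$ such that $|\bu_r(x)|>3L$ for $x\in F$ and $r\le\rho_0$.

\emph{Step 3. A doubling radius.} We show that, if $L$ is large enough, then for each $x\in F_0$ there is $r_x>\rho_0$ such that
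\begin{equation}\label{radius}
L\le|\bu_{r_x}(x)|\le2L,\qquad\nu(B_{40r_x}(x))\le40^n\nu(B_{r_x}(x)).
\end{equation}
The function $r\mapsto|\bu_r(x)|$ is continuous and tends to $0$ at infinity. Hence there is an interval $[s_1,s_2]\subset(\rho_0,\infty)$ on which it takes values in $[L,2L]$, with the value $2L$ at $s_1$ and $L$ at $s_2$. By \eqref{osc}, inequality \eqref{Pb} applies on this interval, with $\xi=\bu_r(x)$. Owing to \eqref{moll},
\begin{equation}\label{drift}
L\le C\int_{s_1}^{s_2}\delta(x,10r)\,\frac{dr}r .
\end{equation}
Suppose that the second inequality in \eqref{radius} fails for every radius in $[s_1,s_2]$. Then $\delta(x,r)\le\delta(x,40r)/40$ on this interval. Iterating until the radius exceeds $s_2$, and recalling that $\delta(x,\cdot)\le1$, we get $\delta(x,r)\le r/s_2$ for all $r\ge s_1$. The integral in \eqref{drift} is then at most $10$. This is impossible for a sufficiently large $L=L(n)$, which we now fix.

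\emph{Step 4. A local estimate.} We prove that, for every $x_0\in F_0$,
\begin{equation}\label{local}
\hc\big(F_0\cap B_{5r_{x_0}}(x_0)\big)\le C\nu\big(B_{40r_{x_0}}(x_0)\big).
\end{equation}
After translation and scaling, $x_0=0$, $r_{x_0}=1$ and $\rho_0<1$. Put $\xi=\bu_1(0)$ and $V=\overline{B_{30}}$. Since $0$ is regular,
\begin{equation}\label{topscale}
\nu\big(\overline{B_s(y)}\big)\le(31s)^{n-1}<Ks^{n-1},\qquad|\bu_1(y)-\xi|\le C_0\qquad\text{for $y\in V$ and $s\ge1$.}
\end{equation}
Call a pair $(y,r)\in V\times[\rho_0,1]$ \emph{critical} if
$$\nu\big(\overline{B_r(y)}\big)\ge Kr^{n-1}\qquad\text{or}\qquad|\bu_r(y)-\xi|\ge\ep_0L/2 .$$
The critical pairs form a compact set, and none of them has $r=1$. For $x\in\rn$, let $\rho(x)$ be the largest of $\rho_0$ and the numbers $r-|x-y|/20$, with $(y,r)$ critical. Then $\rho_0\le\rho<1$, and $\rho$ has Lipschitz constant at most $1/20$.

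Let $x\in V$. No pair $(x,r)$ with $r>\rho(x)$ is critical. By \eqref{topscale} and a passage to the limit, $\delta(x,r)\le K$ for all $r\ge\rho(x)$, and $|\bu_r(x)-\xi|\le\ep_0L/2$ for $\rho(x)\le r\le1$. For the latter radii, \eqref{osc} gives
$$\fint_{B_{10r}(x)}|\bu-\xi|\,dy\le C_0+\ep_0L/2\le\ep_0|\xi| .$$
By \eqref{Pb} and \eqref{moll},
\begin{equation}\label{good}
|\E\bu_r(x)|+|\partial_r\bu_r(x)|\le Cr^{-n}\nu(B_{10r}(x))\qquad\text{for $x\in V$ and $\rho(x)\le r\le1$.}
\end{equation}
Consider the Lipschitz field $\bv(x)=\bu_{\rho(x)}(x)-\bu_1(x)$. Inequality \eqref{good} implies that, a.e.\ in $V$,
$$|\bv(x)|\le C\int_0^1\frac{\nu(B_{10r}(x))}{r^n}\,dr,\qquad|\E\bv(x)|\le C\,\frac{\nu(B_{10\rho(x)}(x))}{\rho(x)^n}+C\nu(B_{40}).$$
If $|x-z|<10\rho(x)$, then $\frac23\rho(z)\le\rho(x)\le2\rho(z)$. Hence, by Fubini's theorem,
$$\int_V(|\bv|+|\E\bv|)\,dx\le C\nu(B_{40}).$$
Let $\bw$ be the product of $\bv$ and a fixed function in $C_0^\infty(B_{30})$ that equals $1$ on $B_{26}$. Then
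\begin{equation}\label{Ew}
\|\E\bw\|_{L^1(\rn)}\le C\nu(B_{40}).
\end{equation}

Now let $x\in F_0\cap B_5$. Since $|\bu_{\rho_0}(x)-\xi|>L$, the pair $(x,\rho_0)$ is critical. Therefore $\rho(x)=r-|x-y|/20$ for some critical pair $(y,r)$. In particular, $|x-y|<20r$. Moreover,
$$r\le\rho(y)\le\rho(x)+|x-y|/20=r,$$
so that $\rho(y)=r$. As $x$ is regular,
$$\nu\big(\overline{B_r(y)}\big)\le\nu(B_{21r}(x))<Kr^{n-1}.$$
The pair $(y,r)$ must thus be critical because $|\bu_r(y)-\xi|\ge\ep_0L/2$. If $z\in B_r(y)$, then $z\in B_{26}$ and $r/2\le\rho(z)\le2r$. By \eqref{osc} at $(y,r)$ and by \eqref{topscale},
$$|\bw(z)|\ge\ep_0L/2-2C_0\ge1 .$$
Hence $M\bw(x)\ge21^{-n}$. Corollary \ref{cap} and \eqref{Ew} now yield \eqref{local}.

\emph{Step 5. Conclusion.} The radii $r_x$ are bounded, since $L\le Cr_x^{-n}\|\bu\|_{L^1(\rn)}$. Choose points $x_j\in F_0$ such that the balls $B_{r_{x_j}}(x_j)$ are pairwise disjoint and the balls $B_{5r_{x_j}}(x_j)$ cover $F_0$. By \eqref{local} and \eqref{radius},
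$$\hc(F_0)\le C\sum_j\nu\big(B_{r_{x_j}}(x_j)\big)\le C\nu(\rn).$$
This is \eqref{goal}.
\end{proof}

Estimates for the content carry over to measures. If $\mu$ satisfies \eqref{measure} with $\alpha\ge n-1$, then $\mu(B_r(x)\cap\Omega)\le2^\alpha C_\mu r^\alpha$ for all $x\in\rn$. The subadditivity of $s\mapsto s^{(n-1)/\alpha}$ gives
\begin{equation}\label{mucontent}
\mu(G)^{\frac{n-1}\alpha}\le2^{n-1}C_\mu^{\frac{n-1}\alpha}\,\hc(G)\qquad\text{for Borel sets $G\subset\Omega$.}
\end{equation}
The decreasing rearrangement of a function $\phi$ with respect to a measure $\mu$ is
$$\phi^*_\mu(s)=\inf\{t\ge0:\mu(\{|\phi|>t\})\le s\}.$$
Given $\bu$, we write $f^*=|\E\bu|^*_{\Ln}$ and $g^*=|\bu_{|\partial\Omega}|^*_{\hh}$, and set
$$\Phi(s)=\frac1s\int_0^{s^{\frac n{n-1}}}f^*(r)\,dr+\int_{s^{\frac n{n-1}}}^\infty r^{-\frac{n-1}n}f^*(r)\,dr+\frac1s\int_0^sg^*(r)\,dr\qquad\text{for $s>0$.}$$
The sum of the first two terms equals $\int_0^\infty\min\{s^{-1},r^{-(n-1)/n}\}f^*(r)\,dr$. Hence $\Phi$ is non-increasing and $s\Phi(s)$ is non-decreasing. In particular, a constant factor in the argument of $\Phi$ changes its value at most by a constant factor.

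The next two results are \cite[Theorems 3.1 and 3.2]{CM} with the endpoint $\alpha=n-1$ added. We use the former theorem only for the Lebesgue measure, where it states that
\begin{equation}\label{CMleb}
|\bu|^*_{\Ln}(s)\le C\Phi\big(s^{\frac{n-1}n}\big)\qquad\text{for $s>0$ and $\bu\in E^{1,1}(\Omega)\cap C_b(\overline\Omega)$.}
\end{equation}

\begin{theorem}\label{rearr}{\bf [Rearrangement estimate]}
Let $\Omega$ be an open subset of $\rn$, $n\ge2$, and let $\mu$ satisfy \eqref{measure} with $n-1\le\alpha\le n$. There is $C=C(n,\alpha,C_\mu)$ such that
\begin{equation}\label{rearr1}
|\bu|^*_\mu(s)\le C\Phi\big(s^{\frac{n-1}\alpha}\big)\qquad\text{for $s>0$ and $\bu\in E^{1,1}(\Omega)\cap C_b(\overline\Omega)$.}
\end{equation}
\end{theorem}

\begin{proof}
Fix $s>0$. We may assume that $0<\Phi(s)<\infty$. The Riesz--Wiener inequality \cite[Chapter 3, Theorem 3.8]{BS} bounds $(M\bar\bu)^*_{\Ln}(r)$ by $C$ times the mean of $|\bu|^*_{\Ln}$ over $(0,r)$. Together with \eqref{CMleb} and the monotonicity of $s\Phi(s)$, it gives
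$$(M\bar\bu)^*_{\Ln}\big(s^{\frac n{n-1}}\big)\le Cs^{-\frac n{n-1}}\int_0^{s^{\frac n{n-1}}}r^{-\frac{n-1}n}\,s\Phi(s)\,dr\le C\Phi(s).$$
Let $t=C_1\Phi(s)$, with $C_1=C_1(n)$ large. Then $\Ln(\{M\bar\bu>t\})\le s^{n/(n-1)}$ and $t\ge g^*(s)$. By \eqref{level2},
$$\hc(\{x\in\Omega:|\bu(x)|>Ct\})\le\frac Ct\Big(\int_0^{s^{\frac n{n-1}}}f^*\,dr+\int_0^sg^*\,dr\Big)\le s .$$
Owing to \eqref{mucontent}, $|\bu|^*_\mu\big(2^\alpha C_\mu s^{\alpha/(n-1)}\big)\le C\Phi(s)$. This is \eqref{rearr1}, after a change of variable.
\end{proof}

\begin{theorem}\label{reduction}{\bf [Reduction principle]}
Let $\Omega$, $\mu$ and $\alpha$ be as in Theorem \ref{rearr}. Let $X$, $Y$, $Z$ be rearrangement-invariant spaces on $(0,\infty)$. Assume that there is a constant $C'$ such that, for every non-increasing $\varphi\ge0$,
$$\Big\|s^{-\frac{n-1}\alpha}\int_0^{s^{\frac n\alpha}}\varphi\,dr+\int_{s^{\frac n\alpha}}^\infty r^{-\frac{n-1}n}\varphi\,dr\Big\|_Y\le C'\|\varphi\|_X,\qquad\Big\|s^{-\frac{n-1}\alpha}\int_0^{s^{\frac{n-1}\alpha}}\varphi\,dr\Big\|_Y\le C'\|\varphi\|_Z .$$
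Then there is $C=C(n,\alpha,C_\mu)$ such that
$$\big\||\bu|^*_\mu\big\|_Y\le CC'\big(\|f^*\|_X+\|g^*\|_Z\big)\qquad\text{for $\bu\in E^{1,1}(\Omega)\cap C_b(\overline\Omega)$.}$$
\end{theorem}

\begin{proof}
Take the norm in $Y$ of both sides of \eqref{rearr1}, and apply the two assumptions with $\varphi=f^*$ and $\varphi=g^*$, respectively.
\end{proof}

\section{Sobolev type inequalities}\label{sec4}

Recall that the norm in the Lorentz space $L^{P,q}(\Omega,\mu)$ is equivalent to
$$\Big(\int_0^\infty t^{q-1}\mu(\{|\bu|>t\})^{\frac qP}\,dt\Big)^{\frac1q},$$
and that $L^{P,q}(\Omega,\mu)\subset L^P(\Omega,\mu)$ if $q\le P$.

\begin{theorem}\label{main}{\bf [Subcritical Sobolev inequality]}
Let $n\ge2$, $1\le p<n$ and $q=\frac{p(n-1)}{n-p}$.

{\rm (i)} There is $C=C(n,p)$ such that
\begin{equation}\label{main1}
\Big(\int_\Omega|\bu|^q\,d\hc\Big)^{\frac1q}\le C\big(\|\E\bu\|_{L^p(\Omega)}+\|\bu\|_{L^q(\partial\Omega)}\big)
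\end{equation}
for every open set $\Omega\subset\rn$ and every $\bu\in E^{1,p}(\Omega)\cap C_b(\overline\Omega)$.

{\rm (ii)} If, in addition, $\mu$ satisfies \eqref{measure} with $n-1\le\alpha\le n$, then
\begin{equation}\label{main2}
\|\bu\|_{L^{\frac{\alpha p}{n-p},\,q}(\Omega,\mu)}\le C(n,p,\alpha)\,C_\mu^{\frac{n-p}{\alpha p}}\big(\|\E\bu\|_{L^p(\Omega)}+\|\bu\|_{L^q(\partial\Omega)}\big).
\end{equation}
In particular, inequality \eqref{basic} holds.

{\rm (iii)} If $0<\alpha<n-1$, there exist an open set $\Omega$ and a measure $\mu$ satisfying \eqref{measure} for which \eqref{basic} fails, whatever the constant $C$.
\end{theorem}

\begin{proof}
Since $\bu$ has bounded support, it belongs to $E^{1,1}(\Omega)$. Denote by $\mathcal N$ the left-hand side of \eqref{main1}. It is finite, because $\bu$ is also bounded. By \eqref{mucontent}, for every $\mu$ as in (ii),
\begin{equation}\label{transfer}
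\|\bu\|_{L^{\frac{\alpha p}{n-p},\,q}(\Omega,\mu)}\le C(n,p,\alpha)\,C_\mu^{\frac{n-p}{\alpha p}}\,\mathcal N .
\end{equation}
Thus (ii) follows from (i), since $q\le\frac{\alpha p}{n-p}$.

For $p=1$, part (i) is \eqref{level1}. Let $p>1$, so that $q>1$, and allow the constants to depend on $p$. Multiply \eqref{level2} by $t^{q-1}$ and integrate over $(0,\infty)$. This gives
$$\mathcal N^q\le C\int_\Omega(M\bar\bu)^{q-1}|\E\bu|\,dx+C\int_{\partial\Omega}|\bu|^q\,d\hh .$$
Observe that $(q-1)\frac p{p-1}=\frac{np}{n-p}$. The maximal theorem and \eqref{transfer}, with $\mu=\Ln$, show that
$$\|M\bar\bu\|_{L^{\frac{np}{n-p}}(\rn)}\le C\mathcal N .$$
By H\"older's inequality,
$$\mathcal N^q\le C\mathcal N^{q-1}\|\E\bu\|_{L^p(\Omega)}+C\|\bu\|^q_{L^q(\partial\Omega)},$$
and Young's inequality yields \eqref{main1}.

As for (iii), fix a unit vector $\xi$. Let $\Omega=\bigcup_{j\ge1}B_1(4^j\xi)$, and let $\mu$ be the Lebesgue measure on $\Omega$. A ball of radius $r$ meets at most $C\log(2+r)$ components of $\Omega$. Hence \eqref{measure} holds for every $\alpha\in(0,n]$. Let $\bu=\xi$ on the closures of the first $k$ components, and $\bu=0$ on the remaining ones. Then $\E\bu=0$, and \eqref{basic} would imply that
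$$k^{\frac{n-p}{\alpha p}}\le Ck^{\frac{n-p}{(n-1)p}}\qquad\text{for all $k$.}$$
This forces $\alpha\ge n-1$.
\end{proof}

We conclude with the borderline exponent $p=n$. The exponential inequality of \cite[Theorem 4.3]{CM} also persists at the endpoint $\alpha=n-1$.

\begin{theorem}\label{critical}{\bf [Critical Sobolev inequality]}
Let $\Omega$, $\mu$ and $\alpha$ be as in Theorem \ref{rearr}, and assume that $\Ln(\Omega)$, $\mu(\Omega)$ and $\hh(\partial\Omega)$ are finite. There is a constant $C$, depending on these three numbers and on $n$, $\alpha$, $C_\mu$, such that
$$\|\bu\|_{\exp L^{\frac n{n-1}}(\Omega,\mu)}\le C\Big(\|\E\bu\|_{L^n(\Omega)}+\|\bu\|_{\exp L^{\frac n{n-1}}(\partial\Omega)}\Big)$$
for every $\bu\in E^{1,n}(\Omega)\cap C_b(\overline\Omega)$.
\end{theorem}

\begin{proof}
Put $\mathfrak e(s)=\big(\log(2+1/s)\big)^{(n-1)/n}$. On a finite measure space, the norm of a function $\phi$ in $\exp L^{n/(n-1)}$ is equivalent to $\sup_{s>0}\phi^*(s)/\mathfrak e(s)$, with constants depending on $n$ and on the total measure \cite[Chapter 4, Section 6]{BS}. Since $f^*$ vanishes beyond $\Ln(\Omega)$, H\"older's inequality bounds the first two terms of $\Phi(s)$ by $C\mathfrak e(s)\|\E\bu\|_{L^n(\Omega)}$. Since $\frac1s\int_0^s\mathfrak e\,dr\le C\mathfrak e(s)$, the third term is at most $C\mathfrak e(s)\|\bu\|_{\exp L^{n/(n-1)}(\partial\Omega)}$. Finally, $\mathfrak e(s^{(n-1)/\alpha})\le C\mathfrak e(s)$, and the conclusion follows from \eqref{rearr1}.
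\end{proof}

\end{document}
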